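\documentclass[12pt]{article}

\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[hypertexnames=false]{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{prop}{Proposition}[section]
\newtheorem{cor}{Corollary}[section]
\theoremstyle{definition}
\newtheorem{rem}{Remark}[section]
\numberwithin{equation}{section}

\newcommand{\pd}{\partial}
\newcommand{\ep}{\varepsilon}
\newcommand{\re}{\mathbb R}
\newcommand{\ov}{\overline}
\newcommand{\tr}{\operatorname{tr}}

\begin{document}

\title{Regularity for convex solutions of Monge-Amp\`ere type equations by doubling}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We characterize the regular points of convex viscosity solutions for a class of concave equations which contains the real, complex, and quaternionic Monge-Amp\`ere and Hessian equations, and all other elliptic equations given by hyperbolic polynomials. We also show that entire convex solutions are quadratic. The proof combines a doubling inequality with a decay estimate for sections, measured in the order defined by the elliptic cone.
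\end{abstract}

\section{Introduction}

This paper gives a necessary and sufficient condition for the interior regularity of convex viscosity solutions of
\begin{equation}\label{eq}
F(D^2u)=f>0.
\end{equation}
Let $\Gamma$ be an open convex cone of symmetric $n\times n$ matrices which contains the positive definite ones, and write $A\preceq B$ if $B-A\in\ov\Gamma$. We assume that $F$ is continuous on $\ov\Gamma$ and that
\begin{itemize}
\item[(F1)] $F$ is concave, homogeneous of degree one, positive in $\Gamma$, and zero on $\pd\Gamma$;
\item[(F2)] $-\xi\otimes\xi\notin\ov\Gamma$ for every $\xi\in\re^n\setminus\{0\}$;
\item[(F3)] for some $N\ge1$, we have $B\preceq (F(B)/F(A))^N A$ whenever $A\in\Gamma$ and $A\preceq B$.
\end{itemize}
The model is $F=\det^{1/n}$ with $N=n$, but no symmetry of $F$ is assumed. For a convex function $u$, let $V_u(x)$ be the linear space of those $y$ for which $u$ is affine on $[x-ty,x+ty]$ for some $t>0$. Let $\Pi_u(x)$ be the orthogonal projection onto $V_u(x)^\perp$.

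\begin{thm}\label{thm:reg}
Let $F$ satisfy \emph{(F1)--(F3)}, and let $u$ be a convex viscosity solution of \eqref{eq} on a convex domain $\Omega\subset\re^n$, with $0<f\in C^\alpha(\Omega)$, $0<\alpha<1$. Then $u$ is $C^2$ near $x\in\Omega$ if and only if
\begin{equation}\label{crit}
F(\Pi_u(x))>0.
\end{equation}
If $F$ is smooth in $\Gamma$, then near such a point $u$ is $C^{2,\alpha}$, and $u$ is smooth if $f$ is smooth. In particular, these conclusions hold in all of $\Omega$ when $u$ is strictly convex.
\end{thm}

\begin{thm}\label{thm:Liou}
Let $F$ satisfy \emph{(F1)--(F3)}. Then every convex viscosity solution of $F(D^2u)=1$ on $\re^n$ is a quadratic polynomial.
\end{thm}

\begin{cor}\label{cor}
If $N=2$ in Theorem \ref{thm:reg}, then \eqref{crit} holds at every point.
\end{cor}

The main examples come from G\aa rding's theory \cite{Ga,HL}. Let $\mathcal P$ be a homogeneous polynomial of degree $N$ with $\mathcal P(I)>0$, such that $t\mapsto\mathcal P(X+tI)$ has only real roots for every symmetric $X$. Let $\Gamma$ be the component of $\{\mathcal P>0\}$ containing $I$. Suppose that $\mathcal P$ is elliptic, in the sense that $\Gamma$ contains the positive definite matrices and $t\mapsto \mathcal P(I+t\xi\otimes\xi)$ is nonconstant for each $\xi\neq0$. Then $F=\mathcal P^{1/N}$ satisfies (F1) and (F2). For $A\in\Gamma$ we have $\mathcal P(tA-B)=\mathcal P(A)\prod_i(t-\mu_i)$ with real $\mu_i$, and $B\preceq(\max\mu_i)A$. If $A\preceq B$, all $\mu_i\ge1$, so $\max\mu_i\le\prod\mu_i=\mathcal P(B)/\mathcal P(A)$. This is (F3).

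The class thus contains the real, complex, and quaternionic Monge-Amp\`ere and $k$-Hessian operators, the products $\prod(\lambda_{i_1}+\dots+\lambda_{i_p})$ of eigenvalue sums, and $u_{11}u_{22}\cdots u_{nn}$. It also contains $\sqrt{FF_1}$ for any $F$ in the class and any $F_1$ satisfying (F1) on the same cone. Condition \eqref{crit} says that $V_u(x)=\{0\}$ for the real determinant, that $\dim V_u(x)\le n-k$ for $\sigma_k$, and that $V_u(x)$ contains no complex line for the complex determinant.

\smallskip
For the real determinant, both theorems are classical. Pogorelov \cite{P} proved that strictly convex solutions of $\det D^2u=1$ are smooth, and completed the Liouville theorem of J\"orgens and Calabi. Caffarelli \cite{C1,C2} located the singularities and treated H\"older $f$. Shankar and Yuan \cite{SY} reproved Pogorelov's regularity theorem by a doubling argument, which is the starting point of this paper. For $\sigma_k$, the estimate of Chou and Wang \cite{CW} gives regularity in the presence of an admissible barrier. See \cite{M,Hu} for its use on convex solutions, and \cite{CY} for the Liouville theorem when $k=2$. Corollary \ref{cor} extends Alexandrov's planar theorem \cite{A} and the results of \cite{M,ZZ2} for $\sigma_2$.

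\smallskip
The closest results are recent. Zhou and Zhu \cite{ZZ1} proved that $C^2$ convex entire solutions of $\sigma_k=1$ are quadratic. They also proved regularity of convex solutions with zero boundary values and $f=1$, for $\sigma_k$ and the elliptic limits of its affine transforms. Chen, Hu, and Sheng \cite{CHS} obtained Pogorelov estimates and the Liouville theorem for smooth convex solutions of the complex Monge-Amp\`ere equation. Both works rely on computations special to the operator. We know of no earlier version of either theorem for general hyperbolic polynomials, nor of Theorem \ref{thm:Liou} for the quaternionic Monge-Amp\`ere equation or the higher complex Hessian equations. In another direction, \cite{HS} and \cite{DHH} treat nonconvex solutions of the complex equation under a quadratic lower bound or a $C^{1,\beta}$ bound; see also \cite{JLZ,HLT}. Those results are not contained in ours.

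\smallskip
Our argument does not differentiate the equation. The doubling inequality, Proposition \ref{prop:doub}, comes from touching $u$ with a mollification of itself plus a barrier. This contact argument, and the weighted maximum used to iterate it, appear for the complex determinant in \cite{DHH}; see also \cite{HS}, and \cite{Gu} for the role of strict subsolutions. The iteration needs barriers of polynomial strength at every scale, and producing them is the main new step. For general $F$, Alexandrov's maximum principle gives no uniform rate at which sections shrink. We show in Proposition \ref{prop:decay} that they nevertheless shrink geometrically in the order $\preceq$, which is all that the barriers require.

\begin{rem}
Neither (F2) nor (F3) can be dropped, even for strictly convex solutions. If $-\xi\otimes\xi\in\ov\Gamma$, then $|x|^2/(2F(I))+|\xi\cdot x|$ solves $F=1$. Next, for $X>0$ let $F(X)$ be the unique $t\in(0,\lambda_{\min}(X))$ with $\det(X-tI)=t^n$. This operator is smooth and satisfies (F1) and (F2). For $n\ge3$, Pogorelov's singular solution plus $|x|^2/2$ solves $F=1$.
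\end{rem}

\section{Properties of the cone order}

A convex $u$ is a viscosity solution of \eqref{eq} if $F(D^2\phi)\ge f$ wherever a $C^2$ function $\phi$ touches $u$ from above, and $F(D^2\phi)\le f$ wherever $\phi$ touches $u$ from below with $D^2\phi\in\Gamma$. In this section, a \textit{solution} is a convex viscosity solution with $f$ continuous and $1/2\le f\le2$. We call a constant \textit{universal} if it depends only on $n$ and $N$. We write $Q(x)=x\cdot Qx$ and $\Delta_y^2u(x)=u(x+y)+u(x-y)-2u(x)$.

The usual inequality $A\le B$ implies $A\preceq B$. Also $\Gamma+\ov\Gamma\subset\Gamma$, and by (F1), $F$ is nondecreasing for $\preceq$. For $Q>0$, set
$$
|\xi|_Q=\min\{t\ge0:\ \xi\otimes\xi\preceq t^2Q\}.
$$
This is a norm, by (F2) and the inequality $(\xi+\eta)\otimes(\xi+\eta)\le(a+b)(\xi\otimes\xi/a+\eta\otimes\eta/b)$ for $a,b>0$. If $Q\preceq\kappa Q'$, then $|\xi|_{Q'}\le\sqrt\kappa\,|\xi|_Q$.

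For $M\ge1$, we say that $F$ is \textit{$M$-normalized} if $M^{-1}\le F(I)\le M$ and $|\xi|_I^2\ge|\xi|^2/M$ for all $\xi$. Every $F$ is $M$-normalized for some $M$. Considering a top eigenvector of $B$, we then have
\begin{equation}\label{order}
0\le B\preceq tI\quad\Longrightarrow\quad B\le MtI.
\end{equation}
Finally, if $T$ is an invertible matrix and $s>0$, then
\begin{equation}\label{affine}
\tilde u(y)=u(Ty)/s\quad\text{solves}\quad\tilde F(D^2\tilde u)=f(Ty),\qquad\tilde F(X)=F(sT^{-\top}XT^{-1}).
\end{equation}
The operator $\tilde F$ satisfies (F1)--(F3) on the transformed cone, with the same $N$.

\subsection{Doubling inequality under a barrier}

Let $u$ be a solution on $B_1$ with $|u|\le M$ and $|f-1|\le\omega$, where $0<\omega\le1/4$. Then $u$ is $8M$-Lipschitz on $B_{3/4}$. Fix a standard mollifier $\chi$ supported in $\ov B_1$, positive and radially decreasing in $B_1$. For $x\in B_{1/2}$ put
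$$
u_t(x)=\int u(x+ty)\chi(y)\,dy,\qquad W(x)=\max_{0\le t\le1/4}\frac{u_t(x)-u(x)}{t^2+\omega}\ge0.
$$
For $t>0$, we have
\begin{equation}\label{moll}
F(D^2u_t)\ge1-\omega,\qquad\pd_tu_t\le\tfrac t2\,\Delta u_t.
\end{equation}
Indeed, $u$ is twice differentiable almost everywhere, with $F(D^2u)\ge f$ at such points. The singular part of the measure $D^2u$ is nonnegative, so Jensen's inequality gives the first claim. For the second, the function $\psi(y)=\int_{|y|}^1r\chi(r)\,dr$ satisfies $D\psi=-y\chi$ and $0\le\psi\le\chi/2$. Integration by parts gives $\pd_tu_t=t\int\Delta u(x+ty)\psi(y)\,dy$, and $\Delta u\ge0$.

\begin{prop}[Doubling inequality]\label{prop:doub}
Let $u$ be as above, with $F$ $M$-normalized. Let $D\subset\subset B_{1/2}$ be open, $x_0\in D$, and $0<s\le1$. Suppose $w$ is smooth, $D^2w\succeq sI$, and $z=u-w$ satisfies
$$
z(x_0)=0,\qquad z\ge-(n+1)s\ \text{ in }D,\qquad z\ge s/2\ \text{ on }\pd D.
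$$
Then, with $c_1=1/(8(n+1))$,
$$
W(x_0)\le(1-c_1)\max_{\ov D}W+C(n,N,M)\,s^{-N}.
$$
\end{prop}

\begin{proof}
Let $H=\max_{\ov D}W$ and $\sigma=H/(4(n+1)s)$. We may assume $\sigma\ge1$, since otherwise $H\le4(n+1)$. Let $(x_1,t_1)$ be a maximum point of
$$
\frac{u_t(x)-u(x)}{t^2+\omega}-\sigma z(x)\qquad\text{on }\ov D\times[0,1/4],
$$
and let $v$ be the value of the quotient there. Then $W(x_0)\le v-\sigma z(x_1)$. If $x_1\in\pd D$, this gives $W(x_0)\le(1-c_1)H$. Otherwise $W(x_0)\le v+H/4$, and it suffices to show
$$
v\le H/4+Cs^{-N}.
$$
This is clear if $t_1=0$. Put $\tau=\sigma(t_1^2+\omega)\ge\omega$. If $\tau\ge1$, the Lipschitz bound gives
$$
v\le8M(t_1^2+\omega)^{-1/2}\le8M\sqrt\sigma\le H/4+C/s.
$$

It remains to consider $t_1>0$ and $\tau<1$. Let $B=D^2u_{t_1}(x_1)\ge0$. The $t$ derivative of the quotient is nonnegative at the maximum, so \eqref{moll} gives $v\le\tr B/4$. Up to a constant, $(u_{t_1}+\tau w)/(1+\tau)$ touches $u$ from below at $x_1$. Hence
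$$
1-\omega\le F(B)\le F(B+\tau sI)\le(1+\tau)(1+\omega).
$$
By concavity and $\omega\le\tau<1$,
$$
F(B+sI)\le F(B)+\frac{F(B+\tau sI)-F(B)}{\tau}\le6.
$$
Now (F3) with $A=sI$ gives $B\preceq B+sI\preceq(6M/s)^NsI$. By \eqref{order}, $v\le Cs^{1-N}$.
\end{proof}

\subsection{Decay of sections}

Let $u$ be a solution on a convex domain $\Omega$ with $u\ge0=u(0)$. Given $q\in\re^n$ and $b\ge0$, we define the \textit{sections}
$$
S_s=\{x\in\Omega:u(x)<s\,m(x)\},\qquad m(x)=1+q\cdot x-b|x|^2.
$$
They are convex, contain $0$, and increase with $s$. When $S_s\subset\subset\Omega$, we use John's lemma to fix $Q_s>0$ with
$$
\{Q_s<1/n\}\subset S_s-S_s\subset\{Q_s\le1\}.
$$
In particular $Q_s\le1$ on $\ov S_s$, and $Q_s\le nQ_t$ as matrices for $t\le s$. We write $|\xi|_s=|\xi|_{Q_s}$, and let
$$
E_s=\{y:\ \xi\cdot y\le|\xi|_s\text{ for all }\xi\}
$$
be the dual unit ball, so that $\max_{y\in E_s}\xi\cdot y=|\xi|_s$.

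Let $\delta\le1/(16n)$ be a universal constant, to be fixed in Proposition \ref{prop:decay}. We call $(m,h)$ a \textit{localizer} if
\begin{equation}\label{loc}
S_h\subset\subset\Omega,\qquad m\le n+1\ \text{ and }\ b|x|^2\le n^2\ \text{ on }S_h,\qquad bI\preceq\delta Q_h.
\end{equation}
In that case, for all $0<s\le h$,
\begin{equation}\label{small}
bI\preceq n\delta Q_s,\qquad b|y|^2\le n\delta\ \text{ for }y\in E_s.
\end{equation}
The second inequality follows from the first, since $|y|^2\le|y|_s$ on $E_s$ and $y\otimes y\le|y|^2I$.

The next lemma replaces Alexandrov's maximum principle. For transforms of $\sigma_k$, a boundary estimate weighted in a similar way by the ellipticity in the normal direction was proved in \cite{ZZ1}.

\begin{lemma}\label{lem:Alex}
There are universal $c,c_0\in(0,1)$, independent of $\delta$, such that for every localizer and $0<s\le h$:
\begin{itemize}
\item[(i)] $c\le F(sQ_s)\le4$;
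\item[(ii)] if $s\,m(x_*)-u(x_*)\ge s/4$, then $x_*+c_0E_s\subset\ov S_s$.
\end{itemize}
\end{lemma}

\begin{proof}
(i) If $\bar x$ is the centroid of $S_s$, then $S_s-S_s\subset(n+1)(S_s-\bar x)$. So $S_s$ contains $\bar x+\{Q_s<1/(n(n+1)^2)\}$, where $0\le u\le(n+1)s$. Hence $u-CsQ_s(x-\bar x)$ has an interior maximum, which gives the lower bound.

The function $s(m+(Q_s-1)/2)$ lies below $u$ on $\pd S_s$ and above $u$ at $0$. By \eqref{small}, its Hessian is $\succeq sQ_s/2$. Touching $u$ from below gives the upper bound.

(ii) Let $|\xi|_s=1$ and $d(x)=\max_{y\in\ov S_s}\xi\cdot(y-x)$. On $U=S_s\cap\{d<d_0\}$, with $d_0$ chosen below, consider
$$
\phi=s\left[m+\frac{Q_s-1}{8}+(n+1)\Big(\Big(1-\frac d{d_0}\Big)^2-1\Big)\right].
$$
On $\pd U$, either $\phi\le sm=u$, or $d=d_0$ and $\phi\le0\le u$. By \eqref{small},
$$
D^2\phi\succeq B:=A+2(n+1)s\,d_0^{-2}\,\xi\otimes\xi,\qquad A:=sQ_s/8.
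$$
By (F3), $2(n+1)s\,d_0^{-2}\xi\otimes\xi\preceq(F(B)/F(A))^NA$. Since $|\xi|_s=1$, this forces $(F(B)/F(A))^N\ge d_0^{-2}$. By (i), we can fix a universal $d_0<1$ for which $F(B)>2$. Then $u-\phi$ has no interior minimum, so $u\ge\phi$ in $U$. If $x_*\in U$, it follows that
$$
\frac s4\le s\,m(x_*)-\phi(x_*)\le\frac s8+2(n+1)s\,\frac{d(x_*)}{d_0}.
$$
In either case, $d(x_*)\ge c_0:=d_0/(16(n+1))$. Thus the support function of $\ov S_s-x_*$ dominates that of $c_0E_s$.
\end{proof}

\begin{prop}[Decay of sections]\label{prop:decay}
There are universal $\delta>0$ and $\theta\in(0,1)$ such that every localizer satisfies
$$
Q_{\theta s}\succeq4Q_s\qquad\text{for all }0<s\le h.
$$
\end{prop}

\begin{proof}
Let $\xi$ satisfy $|\xi\cdot x|\le1/4$ on $S_s$. Put $g(x)=m(x)+\xi\cdot x$ and $\mu(t)=\max_{\ov S_t}g$ for $0<t\le s$. Then $1\le\mu\le n+2$.

Let $x_*$ maximize $g$ on $\ov S_{t/2}$. Since $g(x_*)\ge1$, we have $m(x_*)\ge3/4$, so
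$$
t\,m(x_*)-u(x_*)\ge\tfrac t2\,m(x_*)\ge t/4.
$$
By Lemma \ref{lem:Alex}, $x_*+y\in\ov S_t$ for all $y\in c_0E_t$. For such $y$, \eqref{loc} and \eqref{small} give
$$
g(x_*+y)-g(x_*)=(q+\xi)\cdot y-2b\,x_*\cdot y-b|y|^2\ge(q+\xi)\cdot y-C\sqrt\delta.
$$
Maximizing in $y$, we obtain
\begin{equation}\label{incr}
c_0|q+\xi|_t\le\mu(t)-\mu(t/2)+C\sqrt\delta.
\end{equation}
Let $\theta=2^{-J}$, and sum \eqref{incr} over $t=s,s/2,\dots,2\theta s$. The right side telescopes, and $|\cdot|_{\theta s}\le\sqrt n\,|\cdot|_t$ for each such $t$. Therefore $|q+\xi|_{\theta s}\le C(J^{-1}+\sqrt\delta)$. The same holds for $\xi=0$, so
$$
|\xi|_{\theta s}\le C(J^{-1}+\sqrt\delta).
$$
Now write $Q_s=\sum_{i=1}^n\xi_i\otimes\xi_i$. Then $|\xi_i\cdot x|\le1$ on $S_s$, and the last estimate applies to each $\xi_i/4$. By the definition of the norm,
$$
Q_s\preceq C(J^{-1}+\sqrt\delta)^2\,Q_{\theta s}.
$$
Here $C$ does not depend on $J$ or $\delta$. We fix $J$ large and $\delta$ small.
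\end{proof}

In particular, $E_{\theta s}\subset\frac12E_s$.

\subsection{Normalization}

Put $\delta_1=\delta/(4n^3)$. We say that $u$ is \textit{$(h,R)$-pinched at $x$} if $\ov B_{2nR}(x)\subset\Omega$ and there is $Q\ge0$ such that
\begin{equation}\label{pinch}
R^{-2}I\preceq\delta_1Q,\qquad\text{and}\qquad Q(y)\le1\ \text{ whenever }|y|\le R\text{ and }\Delta^2_yu(x)\le2h.
\end{equation}
This condition is unchanged by adding an affine function to $u$. It yields a localizer through a version of Caffarelli's centered sections \cite{C3}.

\begin{lemma}\label{lem:center}
If $u\ge0=u(0)$ is $(h,R)$-pinched at $0$, then it has a localizer $(m,h)$ with $b=R^{-2}$.
\end{lemma}

\begin{proof}
With $m=1+q\cdot x-|x|^2/R^2$, the function $q\mapsto\int_{B_{2nR}}(hm-u)_+\,dx$ is coercive. It is $C^1$, because $u-hm$ is strictly convex and so its zero set is null. At a minimum point $q$, the convex set $S=S_h\cap B_{2nR}$ has centroid $0$. Hence for $x\in S$ and $y=x/n$, both $\pm y$ lie in $S$, and
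$$
0\le u(y)+u(-y)<2h(1-|y|^2/R^2).
$$
So $|y|<R$ and $Q(y)\le1$. Thus $S\subset B_{nR}\cap\{Q\le n^2\}$, and $S=S_h$ by convexity. From $m(-y)>0$ we get $q\cdot x<n$, so $m\le n+1$ on $S_h$. Finally $S_h-S_h\subset\{Q\le4n^2\}$, which gives $Q\le4n^3Q_h$ and $R^{-2}I\preceq\delta Q_h$.
\end{proof}

Let $R_0=1/(8n)$. A solution on $B_1$ is \textit{$M$-normal} if $F$ is $M$-normalized, $|u|\le M$, and $u$ is $(1/M,R_0)$-pinched at $0$.

\begin{lemma}\label{lem:norm}
Let $(m,h)$ be a localizer and $0<s\le h$. Choose $T$ by John's lemma so that $T\ov B_1\subset c_0E_s\subset\sqrt n\,T\ov B_1$. Then the solution $\tilde u$ in \eqref{affine} is $M_0$-normal for a universal $M_0$.
\end{lemma}

\begin{proof}
Put $\tilde Q_t=T^\top Q_tT$, and use the order and norms of $\tilde F$. Lemma \ref{lem:Alex} with $x_*=0$ gives $T\ov B_1\subset\ov S_s$. Hence $0\le\tilde u\le n+1$ on $B_1$, and $\tilde Q_s\le I$. The choice of $T$ means that
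$$
|\zeta|\le c_0|\zeta|_{\tilde Q_s}\le\sqrt n\,|\zeta|\qquad\text{for all }\zeta.
$$
Summing over an orthonormal basis gives $I\preceq n^2c_0^{-2}\tilde Q_s$. Therefore $|\zeta|_I\ge|\zeta|/n$, and $\tilde F(I)$ is comparable to $\tilde F(\tilde Q_s)=F(sQ_s)\in[c,4]$. So $\tilde F$ is normalized with a universal constant.

By Proposition \ref{prop:decay}, there is a universal $k$ such that $Q=\tilde Q_{\theta^ks}$ satisfies $R_0^{-2}I\preceq\delta_1Q$. Suppose $|y|\le R_0$ and $\tilde u(y)+\tilde u(-y)\le\theta^k/4$. By \eqref{small}, $m(Ty)+m(-Ty)\ge1$, so $m\ge1/2$ at one of the points $\pm Ty$. There $u\le\theta^ks/4<\theta^ks\,m$. That point lies in $S_{\theta^ks}$, so $Q(y)\le1$. Thus $\tilde u$ is $(\theta^k/8,R_0)$-pinched at $0$.
\end{proof}

\subsection{Estimates for normal solutions}

\begin{prop}[Hessian bound]\label{prop:Hess}
Let $u$ be $M$-normal with $|f-1|\le\omega$, $0<\omega\le1/4$, and put $\rho=R_0/(64M^2)$. There is $K=K(n,N,M)$ such that
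\begin{equation}\label{Hess}
0\le u(x+y)-u(x)-p\cdot y\le K(|y|^2+\omega)\qquad\text{for }|x|\le\rho,\ p\in\pd u(x),\ |y|\le2\rho.
\end{equation}
If $f=1$, then $u$ is $C^{1,1}$ in $B_\rho$ with $0\le D^2u\le2KI$.
\end{prop}

\begin{proof}
For $|x_0|\le2\rho$ and $|y|\le R_0$, the Lipschitz bound gives $|\Delta_y^2u(x_0)-\Delta_y^2u(0)|\le1/M$. So $u$ is $(h,R_0)$-pinched at $x_0$ with $h=1/(2M)$. To build barriers, we move $x_0$ to the origin and subtract a supporting plane, which does not change $W$. Let $(m,h)$ be the localizer from Lemma \ref{lem:center}. For $k\ge0$, put $s=\theta^kh$ and $r=2^{-k}R_0$. Proposition \ref{prop:decay} gives $r^{-2}I\preceq\delta Q_s$. Set
$$
w=s\left[m-1+\tfrac12Q_s-(n+1)|x|^2/r^2\right],\qquad D=S_s\cap B_r.
$$
Then $D^2w\succeq s(\delta^{-1}-2n-4)r^{-2}I\succeq sI$. The function $z=u-w$ vanishes at $0$. Since $u\ge0$, $m\le n+1$, and $Q_s\le1$ on $\ov D$, we have $z\ge-(n+1)s$ in $D$, and $z\ge s/2$ on $\ov D\cap\pd B_r$. On $\pd S_s$ we have $u=sm$, so again $z\ge s/2$. In the original coordinates, Proposition \ref{prop:doub} now gives
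\begin{equation}\label{doub}
W(x_0)\le(1-c_1)\max_{\ov B_r(x_0)}W+Cr^{-\beta},\qquad\beta=N\log_2(1/\theta),
\end{equation}
for all $|x_0|\le2\rho$ and $r=2^{-k}R_0$.

Fix $\eta\in(0,1)$ with $(1-c_1)(1-\eta)^{-\beta}\le1-c_1/2$. Let $x_0\in B_{2\rho}$ maximize $(2\rho-|x|)^\beta W(x)$ over $\ov B_{2\rho}$, and put $d=2\rho-|x_0|$. Choose $k$ with $\eta d/2<r\le\eta d$. Then $W\le(1-\eta)^{-\beta}W(x_0)$ on $\ov B_r(x_0)$, so \eqref{doub} yields $d^\beta W(x_0)\le C$. Hence $W\le C$ on $\ov B_\rho$.

For $|x|\le\rho$, the function $g(y)=u(x+y)-u(x)-p\cdot y$ is convex and nonnegative. Since $\chi$ has a positive lower bound on $B_{1/2}$, the mean of $g$ over $B_{t/2}$ is at most $C(t^2+\omega)$. The submean inequality on $B_{t/4}(y)$, with $t=4|y|$, gives \eqref{Hess}. If $f=1$, let $\omega\to0$.
\end{proof}

We recall three facts about a concave uniformly elliptic operator $G$ with $G(0)=0$. First, the Dirichlet problem for $G(D^2v)=\text{const}$ in a ball, with continuous boundary data, has a viscosity solution \cite{CIL}. Second, by the Evans-Krylov theorem \cite[Theorem 6.6]{CC}, viscosity solutions of $G(D^2v)=\kappa\in\re$ in $B_r$ satisfy
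\begin{equation}\label{EK}
r^2\|D^2v\|_{L^\infty(B_{r/2})}+r^{2+\alpha_0}[D^2v]_{C^{\alpha_0}(B_{r/2})}\le C\big(\|v\|_{L^\infty(B_r)}+r^2|\kappa|\big).
\end{equation}
Here $\alpha_0\in(0,1)$ and $C$ depend only on $n$ and the ellipticity constants. Third, viscosity solutions of $G(D^2v)=f\in C^\alpha$ are locally $C^{2,\alpha'}$ for $0<\alpha'<\min(\alpha,\alpha_0)$ \cite[Theorem 8.1]{CC}.

\begin{lemma}\label{lem:G}
Let $F$ be $M$-normalized and $L\ge M$. There is a concave operator $G$ on all symmetric matrices, homogeneous of degree one and uniformly elliptic with constants depending only on $n,N,M,L$, such that $G\ge F$ on $\ov\Gamma$ and
\begin{equation}\label{GF}
X\le LI,\ \ G(X)>1/4\quad\Longrightarrow\quad X\in\Gamma,\ \ F(X)=G(X).
\end{equation}
In particular, a $C^{1,1}$ solution with $D^2u\le LI$ is a viscosity solution of $G(D^2u)=f$.
\end{lemma}

\begin{proof}
Let $\mathcal K=\{X\in\ov\Gamma:X\le LI,\ F(X)\ge1/4\}$, a closed subset of $\Gamma$ containing $LI$. A supergradient $a$ of $F$ at $X\in\mathcal K$ satisfies $\tr(aX)=F(X)$, and $\tr(aY)\ge F(Y)\ge0$ on $\ov\Gamma$. By (F3), $LI\preceq(4LM)^NX$, so $\tr a\le C$.

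Let $|\xi|=1$ and $\kappa=2^{N+1}LM$. If $F(X+\kappa\xi\otimes\xi)\le2F(X)$, then (F3) gives $\kappa\xi\otimes\xi\preceq2^NX\preceq2^NLI$, contrary to \eqref{order}. Hence $\kappa\,a(\xi)\ge F(X)\ge1/4$.

Define $G(Y)=\inf\tr(aY)$, over all supergradients at all points of $\mathcal K$. This operator is concave, homogeneous, and uniformly elliptic, with $G\ge F$ on $\ov\Gamma$ and $G=F$ on $\mathcal K$. For $X$ as in \eqref{GF}, we have $G>1/4$ on the segment from $X$ to $LI$. The part of this segment in $\mathcal K$ is therefore relatively open, as well as closed and nonempty. So $X\in\mathcal K$.

The last assertion follows from $G\ge F$ for test functions touching from above, and from \eqref{GF} for those touching from below.
\end{proof}

The next lemma is needed only for nonconstant $f$. Its proof is in the spirit of the error estimates in \cite{CS}.

\begin{lemma}\label{lem:approx}
In the setting of Proposition \ref{prop:Hess}, take $G$ from Lemma \ref{lem:G} with $L=\max(M,4K+1)$. Let $v$ solve $G(D^2v)=1$ in $B_\rho$ with $v=u$ on $\pd B_\rho$. Then
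$$
|u-v|\le C\omega^\gamma\quad\text{in }B_\rho,
$$
where $C$ and $\gamma\in(0,1)$ depend only on $n,N,M$.
\end{lemma}

\begin{proof}
By the maximum principle $|v|\le C$, so we may assume that $\omega$ is small. Since $G\ge F$ and $f\ge1-\omega$, the function $u-(1-2\omega)v$ has no interior maximum. Thus $u-v\le C\omega$.

Let $\bar x\in\pd B_\rho$ and $p\in\pd u(\bar x)$. By \eqref{Hess}, the affine function
$$
u(\bar x)+p\cdot(x-\bar x)+K(2\rho^2-2x\cdot\bar x+\omega)
$$
lies above $v$ on $\pd B_\rho$, hence in $B_\rho$. Evaluating on the radius through $\bar x$, we find
\begin{equation}\label{bdry}
v(x)-u(x)\le C(\rho-|x|+\omega).
\end{equation}
Put $d=\omega^{\alpha_0/8}$ and $\hat v=(1+2\omega)v$. Suppose that $\hat v-u$ attains its maximum at a point $x_1\in B_{\rho-d}$. For $|y|=\sqrt\omega\le d/2$, \eqref{Hess} gives
$$
\Delta_y^2\hat v(x_1)\le\Delta_y^2u(x_1)\le4K|y|^2.
$$
By \eqref{EK} on $B_d(x_1)$ and Taylor's formula,
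$$
D^2\hat v(x_1)\le(4K+C\omega^{\alpha_0/2}d^{-3})I\le LI.
$$
Then \eqref{GF} gives $D^2\hat v(x_1)\in\Gamma$ and $F(D^2\hat v(x_1))=1+2\omega>f(x_1)$. This is impossible, since $\hat v$ touches $u$ from below at $x_1$, up to a constant. So the maximum lies within distance $d$ of the boundary, and \eqref{bdry} gives $v-u\le Cd$.
\end{proof}

\section{Proof of Theorem \ref{thm:reg}}

Take $x=0$ and write $\Pi=\Pi_u(0)$. After subtracting a supporting plane, dividing by $f(0)$, and shrinking $\Omega$, we may assume $u\ge0=u(0)$, $f(0)=1$, and $1/2\le f\le2$.

\smallskip
\noindent
\textit{Step 1: Necessity.} If $u$ is $C^2$ near $0$, then $D^2u(0)\ge0$ vanishes on $V_u(0)$, so $D^2u(0)\le\kappa\Pi$ for some $\kappa>0$. Hence $1\le F(D^2u(0))\le\kappa F(\Pi)$.

\smallskip
\noindent
\textit{Step 2: One flat scale.} Conversely, assume $F(\Pi)>0$, so that $\Pi\in\Gamma$. Fix $R$ with $\ov B_{2nR}\subset\Omega$. Let $Q$ be a multiple of $\Pi$ so large that $R^{-2}I\preceq\delta_1Q$. As $h\downarrow0$, the compact sets $\{|y|\le R:\Delta_y^2u(0)\le2h\}$ decrease to a subset of $V_u(0)$, where $Q$ vanishes. So $u$ is $(h,R)$-pinched at $0$ for some $h>0$.

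Lemmas \ref{lem:center} and \ref{lem:norm}, with $s=\theta^kh$, give $M_0$-normal solutions $\tilde u(y)=u(T_ky)/s$. Since $E_{\theta^kh}\subset2^{-k}E_h$, we have $T_k\to0$. So the $C^\alpha(B_1)$ norm of $f(T_ky)-1$ is at most some $\omega_k\to0$. Let $P$ be the second order Taylor polynomial at $0$ of the function $v$ in Lemma \ref{lem:approx}. By \eqref{EK}, there are universal $A_0,C,\alpha_0,\gamma$ such that
$$
|D^2P|\le A_0,\qquad|\tilde u-P|\le C(r^{2+\alpha_0}+\omega_k^\gamma)\quad\text{in }B_r,\ r\le\rho/2.
$$
Given $\eta>0$, we choose $r$ small and then $k$ large, and replace $u$ by $r^{-2}\tilde u(ry)$. After this linear change of variables, $F$ is $M_0$-normalized, $u$ is a solution on $B_1$, and for some quadratic polynomial $P$,
\begin{equation}\label{flat}
f(0)=1,\qquad[f]_{C^\alpha(B_1)}\le\eta,\qquad|u-P|\le\eta\ \text{ in }B_1,\qquad|D^2P|\le A_0.
\end{equation}

\smallskip
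\noindent
\textit{Step 3: Improvement of flatness.} Let $U$ be any solution on $B_1$ for this $F$, with right side within $\omega\le1/4$ of $1$. Suppose $|U-P|\le\ep$ in $B_1$, where $P$ is quadratic and $A=D^2P$ satisfies $|A|\le2A_0+1$. We first claim that if $\ep\le\ep_0$, then $U$ minus the affine part of $P$ is $M$-normal, with $\ep_0$ and $M$ universal.

Indeed, $U-P-3\ep|x|^2$ has an interior maximum, so $A'=A+6\ep I$ satisfies $A'\ge0$ and $F(A')\ge1/2$. Also $A'\le(2A_0+2)I$, so (F3) gives $I\preceq C_1A'$ with $C_1$ universal. Since $\Delta_y^2U(0)\ge A'(y)-10\ep$, the matrix $Q=C_1A'/(\delta_1R_0^2)$ satisfies \eqref{pinch} as soon as $2/M+10\ep_0\le\delta_1R_0^2/C_1$. This proves the claim.

Lemma \ref{lem:approx} now provides $G$ and $v$ with $G(D^2v)=1$, $|U-v|\le C\omega^\gamma$, and $|v-P|\le\ep':=\ep+C\omega^\gamma$ in $B_\rho$. The constants $\rho,\gamma,\alpha_0$ are now those belonging to $M$. Touching $v$ with $P\pm C\ep'|x|^2$ shows that $|G(A)-1|\le C\ep'$. We apply \eqref{EK} to $v-P$ and the operator $G(A+\cdot)-G(A)$. The Taylor polynomial $P'$ of $v$ at $0$ then satisfies
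$$
|D^2P'-D^2P|\le C(\ep+\omega^\gamma),\qquad|U-P'|\le C\ep r^{2+\alpha_0}+C\omega^\gamma\quad\text{in }B_r,\ r\le\rho/2.
$$
We fix a universal $r$ with $Cr^{\alpha_0}\le1/2$.

\smallskip
\noindent
\textit{Step 4: Hessian bound.} Let $\bar x\in B_{1/2}$ and $U_0(y)=4u(\bar x+y/2)/f(\bar x)$. By \eqref{flat}, $U_0$ is within $\ep^{(0)}=8\eta$ of a quadratic polynomial whose Hessian has norm at most $2A_0$. The right side for $U_j(y)=r^{-2j}U_0(r^jy)$ is within $\omega^{(j)}=2\eta r^{j\alpha}$ of $1$ on $B_1$. Applying Step 3 repeatedly, we obtain quadratic polynomials $P_j$ with $|U_j-P_j|\le\ep^{(j)}$ in $B_1$, where
$$
\ep^{(j+1)}=\tfrac12\ep^{(j)}+C(\omega^{(j)})^\gamma,\qquad|D^2P_{j+1}-D^2P_j|\le C\big(\ep^{(j)}+(\omega^{(j)})^\gamma\big).
$$
The sum of all $\ep^{(j)}+(\omega^{(j)})^\gamma$ is at most $C(n,N,\alpha)\eta^\gamma$. We fix $\eta$ so small that $\ep^{(j)}\le\ep_0$ and $|D^2P_j|\le2A_0+1$ for all $j$, so the iteration never stops.

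It follows that $\Delta_y^2U_0(0)\le C|y|^2$ for $|y|<1$, uniformly in $\bar x$. Since $u$ is convex, $u\in C^{1,1}(B_{1/2})$.

\smallskip
\noindent
\textit{Step 5: Higher regularity.} By Lemma \ref{lem:G}, $u$ solves a concave uniformly elliptic equation $G(D^2u)=f$ in $B_{1/2}$. Hence $u$ is locally $C^{2,\alpha'}$ for some $\alpha'\in(0,\alpha)$. In particular it is $C^2$ near $0$.

If $F$ is smooth, then for small $e\in\re^n$ the difference $u(\cdot+e)-u$ solves a linear uniformly elliptic equation with $C^{\alpha'}$ coefficients. The right side has $C^{\alpha'}$ norm $O(|e|^{\alpha-\alpha'})$. By the Schauder estimate, the second differences of $D^2u$ are $O(|e|^\alpha)$, so $u\in C^{2,\alpha}$. If $f$ is also smooth, the usual bootstrap shows that $u$ is smooth.

Finally, a strictly convex $u$ has $\Pi_u(x)=I\in\Gamma$ at every point. \qed

\begin{proof}[Proof of Corollary \ref{cor}]
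Suppose $\Pi=\Pi_u(0)\notin\Gamma$, and let $t>0$. By (F3),
$$
(1+t)I\preceq\lambda^2(I+t\Pi),\qquad\lambda=(1+t)F(I)/F(I+t\Pi).
$$
As $\Pi\notin\Gamma$, we must have $\lambda^2\ge1+t$. Thus
\begin{equation}\label{sqrt}
F(I+t\Pi)\le F(I)\sqrt{1+t}.
\end{equation}
A solution is not affine on any open set, so $V=V_u(0)\neq\re^n$. Write $x=(x',x'')\in V^\perp\times V$. We may assume $u\ge0$, and $u(0,x'')=0$ for $|x''|\le2a$.

The subdifferential of $u$ is the same at all points $(0,x'')$ with $|x''|\le a$. So by Dini's theorem, as $t\downarrow0$,
$$
u(tx',x'')/t\to g(x'):=\max_{p\in\pd u(0)}p\cdot x',
$$
uniformly for bounded $x'$ and $|x''|\le a$. Let $g$ be differentiable at $e$, with gradient $p\in\pd u(0)$. Given $\ep>0$, choose $\eta$ with $g-p\cdot x'\le\ep\eta$ on $B_\eta(e)$. For small $t$ and $r=\eta t\le a$, we then have $0\le u-p\cdot x'\le2\ep r$ on $B_r(te)\times B_a$. Touching from above with $p\cdot x'+4\ep r(|x'-te|^2/r^2+|x''|^2/a^2)$ and using \eqref{sqrt}, we get
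$$
f(0)/2\le8\ep r\,F(r^{-2}\Pi+a^{-2}I)\le C(a,F)\,\ep.
$$
This is false for small $\ep$.
\end{proof}

\section{Proof of Theorem \ref{thm:Liou}}

As in \cite{ZZ1}, we remove the affine directions and then compare Hessians on large sections with a fixed center.

\smallskip
\noindent
\textit{Step 1: Bounded sections.} The set of slopes $p$ for which $u-p\cdot x$ is bounded below is convex, and it contains all subgradients of $u$. After subtracting a linear function, we may assume that $0$ is in its relative interior. Let $Y$ be its span. Then $u$ is constant along $Y^\perp$, and $u\ge c|x|-C$ on $Y$.

At a point of second differentiability, $D^2u=X_0\oplus0\in\Gamma$. So $Y\neq\{0\}$, and the open convex cone $\Gamma'=\{X:X\oplus0\in\Gamma\}$ of forms on $Y$ is nonempty. It contains every $B>0$, since $B=\ep X_0+(B-\ep X_0)$, and its closure is $\{X:X\oplus0\in\ov\Gamma\}$. Therefore $F'(X)=F(X\oplus0)$ satisfies (F1)--(F3), and $u|_Y$ is a viscosity solution of $F'=1$. We may thus assume $Y=\re^n$. After a translation and the addition of a constant, $u\ge0=u(0)$, and all sublevel sets of $u$ are bounded.

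\smallskip
\noindent
\textit{Step 2: Global Hessian bound.} With $m=1$, the pair $(m,h)$ is a localizer for every $h>0$. Lemma \ref{lem:norm} with $s=h=\theta^{-k}$ gives $M_0$-normal solutions $\tilde u_k(y)=\theta^ku(T_ky)$. By Proposition \ref{prop:decay}, $E_{\theta^{-k}}\supset2^kE_1$. So every point of $\re^n$ lies in $T_kB_\rho$ for large $k$.

By Proposition \ref{prop:Hess}, $0\le D^2\tilde u_k\le2KI$ in $B_\rho$, with $K$ universal. By Lemma \ref{lem:G} and \eqref{EK}, $\tilde u_k$ is $C^2$ there. Applying (F3) for the transformed operator, with $A=D^2\tilde u_k(0)$ and $B=2KI$, we obtain
$$
D^2\tilde u_k(y)\preceq2KI\preceq(2KM_0)^ND^2\tilde u_k(0),\qquad y\in B_\rho.
$$
The inequality between the outer terms is invariant under \eqref{affine}. Hence $u\in C^2(\re^n)$, and
$$
0\le D^2u(x)\preceq(2KM_0)^ND^2u(0)\qquad\text{for all }x\in\re^n.
$$
By \eqref{order}, $D^2u$ is bounded on $\re^n$.

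\smallskip
\noindent
\textit{Step 3: Rigidity.} By Lemma \ref{lem:G}, $u$ solves a single concave uniformly elliptic equation $G(D^2u)=1$ on $\re^n$. Since $0\le u\le C|x|^2$, estimate \eqref{EK} gives $[D^2u]_{C^{\alpha_0}(B_{r/2})}\le Cr^{-\alpha_0}$. Letting $r\to\infty$, we conclude that $D^2u$ is constant. \qed

\end{document}
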